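\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Lem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Et}{\widetilde E}
\newcommand{\Uh}{\widehat U}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Moduli of curves and locally symmetric varieties]{Only finitely many $\mathcal M_g$ are birational to locally symmetric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
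\subjclass[2020]{14H10, 14G35, 14E05, 22E40}
\keywords{moduli of curves, ball quotients, period maps, complex reflections}

\begin{abstract}
The moduli spaces of curves of genus three, four and six are birational, through periods of $K3$ surfaces, to arithmetic quotients of bounded symmetric domains. We prove that nothing of this kind happens in large genus. More precisely, only finitely many of the spaces $\M_{g,n}$ with $g\geq 4$ are birational to the quotient of a bounded symmetric domain by a lattice. The lattice may have torsion, be reducible or be non-arithmetic.
\end{abstract}
\maketitle

\section*{Introduction}
Let $\M_{g,n}$ be the coarse moduli space of smooth complex curves of genus $g$ with $n$ ordered points. A \emph{locally symmetric variety} is a quotient $X=D/\Gamma$, where $D$ is a bounded symmetric domain and $\Gamma$ is any lattice in $\Aut(D)$. We are interested in birational maps
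$$\mathcal P:\M_{g,n}\dashrightarrow D/\Gamma .$$

For $g\leq 3$ and $n=0$ the Jacobian gives such a map. In \cite{K1} and \cite{K2} S. Kond\=o uses $K3$ surfaces to show that $\M_3$ and $\M_4$ are birational to ball quotients. In \cite{A} M. Artebani extends the first of these maps to a compactification of $\M_3$, and in \cite{AK} the two authors show that $\M_6$ is birational to a quotient of a domain of type IV. There are also ball quotient models of spaces of pointed curves of genus at most two \cite{DM,DeM}. It is natural to ask whether this list goes on.

The usual obstructions do not answer the question. It is known that $\M_g$ carries no complete locally symmetric metric of finite volume (see \cite{FW}), but this is already true in genus three. A birational map may add and remove divisors, and the map $D\to X$ may be branched over divisors inside $\M_g$, as it is over the hyperelliptic locus in \cite{K1}. So there is in general no homomorphism from the mapping class group to $\Gamma$. The Kodaira dimension does not help either: $\M_g$ is of general type for large $g$ \cite{HM,EH}, and so are large classes of locally symmetric varieties of large dimension \cite{Ma,HMY}. We prove the following (Theorem \ref{main}).

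\medskip
\emph{There are only finitely many pairs $(g,n)$ with $g\geq 4$ such that $\M_{g,n}$ is birational to a locally symmetric variety. In particular, for $g$ large, $\M_g$ is not birational to a ball quotient or to a connected Shimura variety.}
\medskip

No Hodge theoretic origin is assumed for $\mathcal P$. We do not give a numerical bound for the genus: the one coming from the proof would be enormous.

There are three sections, dealing with the source of $\mathcal P$, with its target, and with the map itself.

In the first section we show that, apart from finitely many $(g,n)$, every divisor in $\M_{g,n}$ is of general type, and so is the divisor of irreducible nodal curves. Hence $\mathcal P$ cannot contract any of them.

In the second section $D$ is a ball or a domain of type IV of large dimension $N$. We show that the mirrors of an arbitrary lattice have exponentially small volume compared with $X$. This produces an $m$-canonical form on $X$ which vanishes to order at least $\eta Nm$ along every branch divisor, where $\eta>0$ is an absolute constant.

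In the third section we first deduce from the topology of $\M_{g,n}$ that $\Gamma$ is generated by reflections and that $D$ is a ball or of type IV, as in the examples coming from $K3$ surfaces. The end of the proof is easiest to describe for $n=0$. The canonical class of $\M_g$ is only $13$ times the generator of the Picard group, so the above form leaves no room for a branch divisor inside $\M_g$. Then $\Gamma$ is a quotient of the mapping class group, and it is generated by $2g+1$ reflections. This is too few in dimension $3g-3$.

The closest non-existence result that we know is due to R. Nakano and H. Matsukawa \cite{NM}. They show that the GIT quotients of nine or more points on the line are not \emph{isomorphic} to Baily--Borel compactifications of arithmetic ball quotients. B. Deroin and J. March\'e remark in \cite{DeM} that the spaces $\M_{g,n}$ do not seem to carry geometric structures in general. We know of no earlier result excluding a birational map for some $\M_g$.

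Several of the tools have a history. The analogue for $\mathcal A_g$ of Proposition \ref{large} was studied by E. Freitag, S. Tsuyumine and R. Weissauer (see \cite{W}), and Lemma \ref{power} is a uniform version of an argument from \cite{CHM}. Counting forms which vanish on mirrors by means of volumes is the method of \cite{GHS}, \cite{Ma} and \cite{HMY}. In those papers the volumes are computed arithmetically. We estimate them geometrically, using the commutator arguments of H. Zassenhaus and T. J\o rgensen \cite{J} and the polynomial bound for systems of lines with few angles \cite{Koo}. Thin parts were used to bound real hyperbolic reflection groups in \cite{FH}.

The standard facts that we use are collected in the Appendix, where they are labelled (M1)--(M5) and (L1)--(L3).

\section{Divisors in moduli spaces of curves}
We denote by $\lambda$, $\kappa$, $\delta_i$ the usual classes on the stack of stable curves, by $\omega$ the relative dualizing sheaf, and we put $\delta'=\sum_{i\geq1}\delta_i$ and $\delta=\delta_0+\delta'$. A variety is \emph{of general type} if its smooth projective models are.

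For $g\geq 3$ let $\M_g^0\subset\M_g$ be the locus of curves without automorphisms, and let $U=U_{g,n}$ be the $n$-th fibre power of the universal curve over $\M_g^0$. This is a smooth variety birational to $\M_{g,n}$. Allowing also irreducible curves with one node and no automorphisms, with the $n$ points away from the node, we get a smooth variety $\Uh=U\cup\Delta_0$, where $\Delta_0$ is a prime divisor.

\subsection{Degenerations}\label{deg}
Consider a family of stable curves of genus $g$ over a disc with coordinate $s$, smooth for $s\neq0$, with an automorphism $\tau$ of order $k$ covering $s\mapsto e^{2\pi i/k}s$. Let $C$ be the central fibre, $\sigma$ the induced automorphism of $C$, and $r$ the order of $\sigma$. We write $\ord$ for the order of vanishing at $s=0$ divided by $k$.

The classifying map to the Kuranishi space of $C$ is equivariant, so it is a function of $s^{k/r}$. Thus, if $t_e$ is the smoothing parameter of a node $e$, then $\ord t_e$ is a positive multiple of $1/r$. We have $\ord\delta=\sum_e\ord t_e$.

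The \emph{age} of a linear map of finite order with eigenvalues $e^{2\pi i\theta_j}$, $0\leq\theta_j<1$, is $\sum\theta_j$. Let $A$ be the age of $\sigma^*$ on $H^0(C,\omega^{2})$. Let $d$ be the degree of $\omega$ on the union of the components of $C$ which are not fixed pointwise by $\sigma$.

\begin{Lem}\label{bounded}
There is an absolute constant $c_0$ such that $A+\ord\delta<2$ implies $r\leq c_0$ and $d\leq c_0$.
\end{Lem}
\begin{proof}
Call \emph{defect} of a linear map of finite order the dimension minus the real part of the trace, that is $\sum(1-\cos2\pi\theta_j)$. It is non-negative and additive in exact sequences. The defect of $\sigma^l$ on $H^0(C,\omega^2)$ is at most $2\pi lA<4\pi l$.

Let $C_i$ be the components of the normalization of $C$. Let $h_i$ be the genus of $C_i$, let $P_i\subset C_i$ be the $p_i$ points over the nodes, and put $\chi_i=2h_i-2+p_i$. Residues give an exact sequence
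\begin{equation}\label{res}
0\to\bigoplus_iH^0(C_i,2K_{C_i}+P_i)\to H^0(C,\omega^2)\to\C^{\{\mathrm{nodes}\}}\to0,
\end{equation}
whose last term is the permutation representation. In particular $\sigma$ moves at most $12$ nodes.

The $i$-th summand in \eqref{res} has dimension $3h_i-3+p_i\geq\chi_i-1$. A non-trivial automorphism of $(C_i,P_i)$ has at most $2h_i+2$ fixed points. In the holomorphic Lefschetz formula, a fixed point with multiplier $a$ contributes $a/(1-a)$ if it is in $P_i$ and $a^2/(1-a)$ otherwise. Both numbers have real part at most $1/2$. So the defect on this summand is at least $\chi_i-2$. It follows that $\chi_i\leq 4\pi l+2$ for every component which is not fixed pointwise by $\sigma^l$.

Take $l=2\cdot12!$. Then $\sigma^l$ fixes all nodes and their branches, so it preserves every component. Its order on $C_i$ is at most $42\chi_i$ by the Hurwitz bound. Hence $r$ is bounded. Finally $C$ has fewer than $2r$ nodes, so it has at most $2r$ components and $d\leq2r(4\pi+2)$.
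\end{proof}

\begin{Lem}\label{age}
Let $g$ be large enough. If $C$ is singular or $\sigma\neq1$, then
$$A+1.1\ord\delta+8\ord\delta'\geq1+\frac{d}{2g-2}.$$
\end{Lem}
\begin{proof}
If $\sigma=1$ then $d=0$ and $\ord\delta\geq1$. The right hand side is at most $2$, so we may assume that $\sigma\neq1$ and $A+\ord\delta<2$. By Lemma \ref{bounded}, for $g$ large some component is fixed pointwise. So $C$ is reducible, and $0.1\ord\delta\geq0.1/c_0\geq d/(2g-2)$. It remains to prove that
$$A+\ord\delta+8\ord\delta'\geq1.$$
If $\sigma$ is an elliptic tail automorphism, then $r\leq6$ and $\ord\delta'\geq1/6$. Otherwise, by (M2), the age of $\sigma$ on the cotangent space $T^*$ of the Kuranishi space is at least one. We show that this age is at most $A+\ord\delta$.

The space $T^*$ is an extension of the first term of \eqref{res} by $\bigoplus\C\,dt_e$. Consider an orbit of $l$ nodes. Then $\sigma^l$ multiplies $dt_e$ by $e^{2\pi i\alpha}$, where $\alpha$ is the fractional part of $l\ord t_e$. The orbit contributes $\alpha+(l-1)/2$ to the age on $T^*$. It contributes $(l-1)/2$ to $A$, through the last term of \eqref{res}, and $l\ord t_e\geq\alpha$ to $\ord\delta$.
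\end{proof}

\subsection{Large genus}
\begin{Prop}\label{large}
For $g$ large enough, every prime divisor $E\subset\M_g$ is of general type.
\end{Prop}
\begin{proof}
Let $\Et$ be a projective resolution of the closure $\overline E\subset\Mb_g$. The general curve in $E$ has no automorphisms, so there is a universal curve over the function field of $\Et$. Let $F$ be the sum of the prime divisors of $\Et$ along which it does not have good reduction. Choose a generically finite surjective morphism $p:Y\to\Et$, with $Y$ smooth and projective, such that the curve extends to a stable family $f:\mathcal C\to Y$. For divisor classes on $Y$ we write $\alpha\preceq\beta$ if $p_*(\beta-\alpha)$ is pseudo-effective.

By (M1), the bundle $V=f_*\omega^2$ is the pull-back of the logarithmic cotangent bundle of the moduli stack. The codifferential $V\dashrightarrow p^*\Omega_{\Et}(\log F)$ is generically surjective, and it is regular along every divisor not contracted by $p$. Its kernel defines a saturated line bundle $\mathcal N\subset V$.

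Let $G$ run over the prime divisors of $Y$ which dominate a component of $F$. Near a general point of $G$ the map $p$ is $(s,y)\mapsto(s^k,y)$, and the covering transformation $\tau$ lifts to $\mathcal C$. A transversal disc is then as in \S\ref{deg}, and we get numbers $k_G,A_G,d_G$. Lemma \ref{age} applies to it by the definition of $F$. Choose a local frame $q_j$ of $V$ with $\tau^*q_j=e^{2\pi i\theta_j}q_j$, $0\leq\theta_j<1$, such that $q_1$ generates $\mathcal N$. Put $\theta_G=\theta_1$.

The bundle $p^*\Omega_{\Et}(\log F)$ has a $\tau$-invariant frame, so the image of $q_j$ in it is divisible by $s^{k\theta_j}$. Taking the determinant on $V/\mathcal N$ we get
\begin{equation}\label{det}
p^*K_{\Et}\succeq13\lambda-\delta-\mathcal N+\sum_Gk_G(A_G-\theta_G-1)G.
\end{equation}

We now bound $\mathcal N$. The inclusion $\mathcal N\subset V$ gives an effective divisor $Z$ on $\mathcal C$ of class $2\omega-f^*\mathcal N$, and
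$$f_*(Z\cdot\omega)=2\kappa-(2g-2)\mathcal N.$$
Since $\omega$ is nef, each component of $Z$ contributes a pseudo-effective class. Over $G$, consider a component of the fibre which is fixed pointwise by $\tau$. At its general point there is a $\tau$-invariant fibre coordinate, so $q_1$ is divisible there by $s^{k\theta_G}$. The degree of $\omega$ on these components is $2g-2-d_G$. Therefore
\begin{equation}\label{conormal}
\mathcal N+\sum_Gk_G\theta_G\Big(1-\frac{d_G}{2g-2}\Big)G\preceq\frac{\kappa}{g-1}.
\end{equation}
Together with \eqref{det} this gives
\begin{equation}\label{both}
p^*K_{\Et}\succeq13\lambda-\delta-\frac\kappa{g-1}+\sum_Gk_G\Big(A_G-1-\frac{d_G}{2g-2}\Big)G.
\end{equation}

On the stack, $\overline E$ is a Cartier divisor. The differential of its local equation gives a non-zero map $\mathcal O_Y(-\overline E)\to\mathcal N$, so $\overline E\succeq-\kappa/(g-1)$ by \eqref{conormal}. By (M3) there is an effective $\Q$-divisor of class $6.1\lambda-\delta_0-5\delta'$. By (M4) the multiplicity of $\overline E$ in it is at most $6.1$. Hence on $Y$
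$$6.1\lambda-\delta_0-5\delta'\succeq-\frac{6.1\,\kappa}{g-1}.$$
We multiply by $2.1$ and use $0\preceq\kappa\preceq12\lambda$. For $g$ large we find
$$13\lambda-\delta-\frac\kappa{g-1}\succeq0.19\lambda-\frac{14\kappa}{g-1}+1.1\delta+8\delta'\succeq0.1\lambda+1.1\delta+8\delta'.$$
Now \eqref{both} and Lemma \ref{age} give $p^*K_{\Et}\succeq0.1\lambda$. Since $\lambda$ is big on $Y$, the class $K_{\Et}$ is big.
\end{proof}

\subsection{Pointed curves}
\begin{Lem}\label{power}
For each $g\geq3$ there is $n_0$ such that, for $n\geq n_0$, the inverse image in $U_{g,n}$ of any irreducible closed subvariety $E\subset\M^0_g$ is of general type.
\end{Lem}
\begin{proof}
Put $J=\Mb_g\setminus\M_g^0$. Choose a line bundle $\mathcal A$ on $\Mb_g$ such that $\mathcal A\otimes\mathcal I_J$ is globally generated. By (M1) and Nakamaye's theorem \cite{Na}, the augmented base locus of $\omega$ does not meet $\M_{g,1}$. So there is $m$, depending only on $g$, such that $\omega^m\otimes\mathcal A^{-1}$ is a line bundle on $\Mb_{g,1}$ whose sections separate the points of $\M_{g,1}$. We take $n_0=m$.

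Let $\Et$ be a projective resolution of $\overline E$ on which the inverse image $F$ of $J$ is a simple normal crossing divisor. The family over $\Et\setminus F$ has maximal variation, so $K_{\Et}+F$ is big \cite{CP}. Choose a non-zero section $\alpha$ of $km(K_{\Et}+F)$ for some $k>0$. Choose also a section $t$ of $\mathcal A$ which vanishes on $J$ but not on $E$.

Let $Z\to\Et$ be a smooth projective compactification of the $n$-th fibre power over $\Et\setminus F$. Let $s_i$ be a section of $\omega^m\otimes\mathcal A^{-1}$, pulled back from the $i$-th factor. Locally on $\Et$ we can trivialize $\mathcal A$, and then $\alpha\prod s_i^k$ is a $km$-canonical form on $Z$ with at most logarithmic poles, all lying over $F$. Indeed, this can be checked after a generically finite base change. There the family is stable over a normal crossing pair, its fibre power is toroidal, and our form is a section of a power of the logarithmic canonical bundle.

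The section $t^{kn}$ vanishes to order at least $kn\geq km$ along every divisor lying over $F$. So $t^{kn}\alpha\prod s_i^k$ is a regular $km$-canonical form on $Z$. As the $s_i$ vary, these forms define a generically finite map.
\end{proof}

\begin{Thm}\label{div}
For all but finitely many $(g,n)$ with $g\geq4$, every prime divisor of $\Uh$ is of general type.
\end{Thm}
\begin{proof}
We may assume either that $g$ is large, or that $g$ is fixed and $n$ is large. A fibre space whose base and general fibre are of general type is itself of general type \cite{V}. Consider the varieties $U_{g-1,n}$ and $U_{g,n-1}$, and the inverse images in $U$ of the prime divisors of $\M_g^0$. All of them are of general type. This follows from (M3) and Proposition \ref{large} in the first case, and from Lemma \ref{power} in the second.

Any other prime divisor of $U$ cuts a non-empty divisor on the general fibre $C^n$. So it has positive degree on one of the $n$ families of coordinate curves, and it is generically finite over $U_{g,n-1}$. Finally, $\Delta_0$ is birationally fibred over $U_{g-1,n}$. The fibre is the symmetric square of a curve of genus $g-1\geq3$, which is of general type.
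\end{proof}

\section{Mirrors}
\subsection{Balls and domains of type IV}
Let $L$ be a complex Hermitian space of signature $(N,1)$ or a real quadratic space of signature $(N,2)$, with $N\geq4$, and let $\F$ be its field of scalars. Let $D$ be the set of maximal negative definite subspaces of $L$. It is a ball or a domain of type IV, of complex dimension $N$. We put $\nu=N\dim_\R\F$. The tangent space at $x\in D$ is $\mathrm{Hom}_\F(x,x^\perp)$, and we give it the Hilbert--Schmidt norm.

For $x\in D$ and $y\in L$ write $y=y^++y^-$ with $y^+\in x^\perp$ and $y^-\in x$. Put
$$a=\la y^+,y^+\ra^{1/2},\qquad b=|\la y^-,y^-\ra|^{1/2},\qquad u_y(x)=b^2,\qquad |y|_x^2=a^2+b^2.$$
Then $|\cdot|_x$ is a Euclidean norm, $|y|_x^2=\la y,y\ra+2u_y(x)$ and $|\la y,y'\ra|\leq|y|_x|y'|_x$.

\begin{Lem}\label{flow}
Let $y\neq0$. The function $x\mapsto\log|y|_x$ is $1$-Lipschitz. On the open set of full measure where $ab\neq0$, the function $\rho=\log(a+b)$ has gradient of length one. Its gradient flow $\Phi^y_s$, $s\geq0$, is injective, replaces $a$ and $b$ by
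$$a_s=a\cosh s+b\sinh s,\qquad b_s=b\cosh s+a\sinh s,$$
and has Jacobian $(a_s/a)^{\nu-1}(b_s/b)\geq(\cosh s)^\nu$.
\end{Lem}
\begin{proof}
Along the geodesic with initial vector $\xi:x\to x^\perp$ the function $u_y$ equals
$$b^2-2t\re\la\xi y^-,y^+\ra+t^2\big(|\xi^*y^+|_x^2+|\xi y^-|_x^2\big)+O(t^3).$$
Hence $|\nabla u_y|=2ab$ and $\Delta u_y=4a^2+2\nu b^2$. The first formula gives the Lipschitz bound. Since $a^2-b^2$ is constant, $a$ and $b$ are functions of $\rho$ with $a'=b$ and $b'=a$. So $|\nabla\rho|=1$ and $\Delta\rho=(\nu-1)b/a+a/b$. The Jacobian is obtained by integrating $\Delta\rho$ along the flow.
\end{proof}

A positive vector $v$ and a root of unity $\zeta\in\F\setminus\{1\}$ define the reflection
$$\sigma_v(y)=y+(\zeta-1)\frac{\la y,v\ra}{\la v,v\ra}v,$$
with fixed hypersurface $H_v=\{x\in D:x\subset v^\perp\}$. If $\la v,v\ra=1$, then $u_v=\sinh^2\rho$ and $\rho$ is the distance from $H_v$.

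Let $\Gamma\subset\Aut(D)$ be a lattice and $X=D/\Gamma$. A \emph{mirror of order $r\geq2$} is a hypersurface $H=H_v$ whose pointwise stabilizer in $\Gamma$ has order $r$. If $\la v,v\ra=1$, we call $v$ a \emph{root} of $H$. For type IV we always have $r=2$. The mirrors are locally finite, and their finitely many $\Gamma$-orbits correspond to the branch divisors of $D\to X$. The stabilizer of $H$ induces a lattice $\Gamma_H\subset\Aut(H)$. For all this see (L2).

Put $k=N+1$ for the ball and $k=N$ for type IV, and let $k\vartheta$ be the Chern form of $K_D$. The form $\vartheta$ is $\nu/(2\pi N)$ times the K\"ahler form, and it restricts to the analogous form on $H$. We write $\Vol$ for the measure $\vartheta^N/N!$ on $D$ and for $\vartheta^{N-1}/(N-1)!$ on $H$. The \emph{tube} of radius $\rho$ over $S\subset H$ is the set of points at distance at most $\rho$ from $H$ whose nearest point on $H$ lies in $S$. By Lemma \ref{flow} the density in normal polar coordinates is $\cosh^{\nu-1}\rho\,\sinh\rho$. So the tube has volume
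\begin{equation}\label{tube}
\Vol(S)\,\frac{\cosh^\nu\rho-1}{N}.
\end{equation}
Our aim is to find tubes of a radius independent of $N$ which overlap only polynomially often.

\subsection{Mirrors of small order}\label{small}
Fix $\ell\in\{2,3,5\}$. In this subsection we only consider mirrors whose order is divisible by $\ell$, and all reflections have $\zeta=e^{2\pi i/\ell}$. Let $H$ be such a mirror, with root $v$. Put
$$Z=\{z\in v^\perp:H_{v+z}\text{ is a mirror}\},\qquad\mu(x)=\inf_{z\in Z\setminus\{0\}}|z|_x\quad(x\in H).$$
Only finitely many $z\in Z$ satisfy $|z|_x\leq1/2$, since their mirrors are at bounded distance from $x$.

\begin{Lem}\label{zas}
There are absolute constants $\varepsilon\in(0,1/100)$ and $c_1$ with the following property. If $\mu(x)<3\varepsilon$, then at most $c_1$ elements $z\in Z$ satisfy $|z|_x\leq8\mu(x)$.
\end{Lem}
\begin{proof}
All norms are taken at $x$, we write $\mu=\mu(x)$, and implied constants are absolute. For $z\in v^\perp$ with $|z|\leq1/2$ put $g_z=\sigma_{v+z}\sigma_v^{-1}$. Then $g_0=1$, and the maps $z\mapsto g_z^{\pm1}$ are Lipschitz for the operator norm, with an absolute constant. For $z\in Z$ the operator $g_z$ represents an element of $\Gamma$. It sends the line $\F v$ to the line spanned by
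\begin{equation}\label{move}
v+\frac{(\zeta-1)z}{\zeta+\la z,z\ra}.
\end{equation}
This line determines $z$, because $q\mapsto q/|\zeta+q|^2$ is increasing on $(-1,1)$.

Let $z\neq z'$ be elements of $Z$ of norm at most $1/2$. The operator $g_{z'}^{-1}g_z=1+O(|z-z'|)$ does not fix $\F v$. If $|z-z'|$ is small, it therefore moves $H$ to a mirror given by a non-zero element of $Z$ of norm $O(|z-z'|)$. So in any case
\begin{equation}\label{sep}
|z-z'|\geq c\mu
\end{equation}
for an absolute $c>0$.

Now let $z_1,z_2\in Z$ be non-zero, of norm at most $8\mu$, and let $W=\F v+\F z_1+\F z_2$. The commutator $h$ of $g_{z_1}$ and $g_{z_2}$ is $1+O(\mu^2)$. If $\varepsilon$ is small, \eqref{sep} forces $h$ to fix the lines spanned by $v$, $v+z_1$ and $v+z_2$. These are positive vectors not orthogonal to $v$, so $h$ is a scalar on $W$. Both $g_{z_i}$ preserve $W$, so $h$ has determinant one on $W$. As $\dim W\leq3$ and $h$ is close to $1$, the scalar is $1$. Thus $g_{z_1}$ and $g_{z_2}$ commute on $W$.

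Suppose that $z_2$ is not orthogonal to $W$. Then $\la\cdot,v\ra$ and $\la\cdot,v+z_2\ra$ are independent on $W$, so
$$(g_{z_2}-1)W=(\sigma_{v+z_2}-\sigma_v)W=\F v+\F z_2.$$
This plane is preserved by $g_{z_1}$, and \eqref{move} gives $z_1\in\F z_2$. By symmetry, $z_1$ and $z_2$ are either proportional, or isotropic and mutually orthogonal.

So the elements of $Z$ of norm at most $8\mu$ span a line or a totally isotropic subspace. In both cases the span has real dimension at most two. Now \eqref{sep} bounds their number.
\end{proof}

We say that $x\in H$ is \emph{thick} if $\mu(x)\geq\varepsilon$, and \emph{thin} otherwise. These notions are $\Gamma$-invariant.

\begin{Lem}\label{half}
If $N$ is larger than an absolute constant, the thick points fill at least half of the volume of $H/\Gamma_H$.
\end{Lem}
\begin{proof}
Let $T$ be the set of thin points in a measurable fundamental domain for $\Gamma_H$. For $x\in T$ choose measurably $z(x)\in Z$ with $|z(x)|_x=\mu(x)$. We apply Lemma \ref{flow} to the domain $H$ and define, almost everywhere, $\Psi(x)=\Phi_1^{z(x)}(x)$. This map is piecewise a diffeomorphism, with Jacobian at least $(\cosh1)^{N-1}$.

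The point $x'=\Psi(x)$ is at distance one from $x$. Hence $\mu(x')<3\varepsilon$ and
$$|z(x)|_{x'}\leq e\,\mu(x)\leq e^2\mu(x')\leq8\mu(x').$$
Moreover $x$ is determined by $x'$ and $z(x)$. By Lemma \ref{zas}, a point of $H/\Gamma_H$ is then the image of at most $c_1$ points of $T$. Therefore $\Vol(T)\leq c_1(\cosh1)^{1-N}\Vol(H/\Gamma_H)$.
\end{proof}

\begin{Lem}\label{angles}
There is a finite set $\mathcal S\subset[0,1)$, independent of $N$ and $\Gamma$, with the following property. Let $v,w$ be roots of distinct mirrors. If $u_w(x)\leq\varepsilon^2/4$ for some thick point $x\in H_v$, then $|\la v,w\ra|\in\mathcal S$.
\end{Lem}
\begin{proof}
We may write $w=cv+y$ with $c\geq0$ and $0\neq y\in v^\perp$. Since $x$ is thick and $u_y(x)=u_w(x)$, we have
$$\varepsilon^2c^2\leq|y|_x^2\leq1-c^2+\varepsilon^2/2.$$
This gives $1-c^2\geq\varepsilon^2/4$. So $y_0=y/\sqrt{1-c^2}$ satisfies $\la y_0,y_0\ra=1$ and $|y_0|_x^2\leq3$. The plane $\F v+\F w$ is positive definite. Hence $\sigma_v$ and $\sigma_w$ have a common fixed point in $D$, and they generate a finite group.

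If $\ell=2$, this group is dihedral of some order $2q$, and $c=|\cos(\pi j/q)|$ for some $j$. If $q\geq3$, it contains the reflection in $v+\tan(\pi/q)y_0$. Then $\sqrt3\tan(\pi/q)\geq\varepsilon$, so $q$ is bounded.

If $\ell=3$ or $5$, the image of the group in $PU(2)=SO(3)$ is generated by two rotations of order $\ell$. So it is cyclic, tetrahedral or icosahedral. We have $c=\cos(\phi/2)$, where $\phi$ is the angle between two of its poles, and this leaves finitely many values.
\end{proof}

\subsection{Mirrors of large order}
These only occur for the ball.

\begin{Lem}\label{jor}
Let $v,w$ be roots of distinct mirrors of orders $r,r'\geq7$. If $u_v(x)\leq r/200$ and $u_w(x)\leq r'/200$ for some $x\in D$, then $\la v,w\ra=0$.
\end{Lem}
\begin{proof}
Suppose that $c=|\la v,w\ra|\neq0$. For a mirror of order $r$ we use the reflection with $\zeta=e^{2\pi i/r}$. Put $\alpha=2\sin(\pi/r)$ and $\beta=2\sin(\pi/r')$. Both have square less than $0.76$.

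Define roots of mirrors of order $r$ by $v_1=\sigma_w(v)$ and $v_{j+1}=\sigma_{v_j}(v)$. Let $y_j$ be the component of $v_j$ orthogonal to $v$, and let $c_j=|\la v_j,v\ra|$. Then $y_1\neq0$ and
$$c_j^2=1-\la y_j,y_j\ra,\qquad c_1^2=1+\beta^2c^2(c^2-1)>0.$$
Moreover $y_{j+1}$ is $y_j$ times a scalar of modulus $\alpha c_j$. If $\alpha c_1<1$, it follows by induction that $c_j$ lies between $c_1$ and $1$, and that $y_j\neq0$ tends to zero. This contradicts the local finiteness of the mirrors. So $\alpha c_1\geq1$, that is,
$$\alpha^2\beta^2c^2(c^2-1)\geq1-\alpha^2>0.24.$$
Since $\alpha\beta\leq4\pi^2/(rr')$, we get $c>1$ and $c\sqrt{c^2-1}>rr'/81$.

On the other hand, put $u=u_v(x)=\sinh^2\rho$ and $u'=u_w(x)=\sinh^2\rho'$. The Cauchy--Schwarz inequality on $x$ and $x^\perp$ gives $c\leq\cosh(\rho+\rho')$. Hence
$$c\sqrt{c^2-1}\leq(1+2u')\sqrt{u(1+u)}+(1+2u)\sqrt{u'(1+u')}.$$
Using $1\leq r/7$ we have $\sqrt{u(1+u)}<0.028\,r$ and $1+2u<0.16\,r$, and similarly for $u'$. So the right hand side is less than $rr'/100$, a contradiction.
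\end{proof}

\subsection{Automorphic forms}
For $t>0$ put
$$\Sigma(t)=\sum_H\Vol(H/\Gamma_H)\,\frac{(1+tr_H)^N-1}{r_HN},$$
where $H$ runs over the $\Gamma$-orbits of mirrors and $r_H$ is the order of $H$.

\begin{Prop}\label{volume}
There are absolute constants $t_0>0$ and $c_2$ such that, for $N$ large enough and for every $\Gamma$,
$$\Sigma(2t_0)\leq N^{c_2}\Vol(X).$$
\end{Prop}
\begin{proof}
Give a mirror of order $r$ the radius $\rho$ defined by $\cosh^\nu\rho=(1+2t_0r)^N$. By \eqref{tube}, the term of $\Sigma(2t_0)$ corresponding to $H$ is the volume of the tube over $H$ modulo the stabilizer of $H$. We choose $t_0$ so small that $2t_0\leq1/200$, and that $\sinh^2(2\rho)\leq\varepsilon^2/4$ for $r\leq6$.

For $r\geq7$ the tube is $\{u_v\leq2t_0r\}$. By Lemma \ref{jor}, a point lies in at most $N$ of these tubes. So the corresponding terms add up to at most $N\Vol(X)$.

An order $r\leq6$ is divisible by some $\ell\in\{2,3,5\}$. Fix $\ell$, and consider the tubes over the thick parts of the mirrors with $r\leq 6$ and $\ell\mid r$. Let $v_1,\dots,v_s$ be roots of the distinct mirrors whose tubes contain a given point. By Lemma \ref{angles}, $|\la v_i,v_j\ra|\in\mathcal S$ for $i\neq j$. The real polynomial
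$$P_i(y)=\prod_{c\in\mathcal S}\big(|\la y,v_i\ra|^2-c^2\big)$$
vanishes at $v_j$ exactly when $j\neq i$. So the $P_i$ are linearly independent, and $s\leq(2N+3)^{2|\mathcal S|}$. By Lemma \ref{half}, the corresponding terms add up to at most $2(2N+3)^{2|\mathcal S|}\Vol(X)$.
\end{proof}

The next lemma takes care of the characters by which $\Gamma_H$ acts on Taylor coefficients. It does not require them to have finite order.

\begin{Lem}\label{twist}
Fix a mirror $H$. Let $\mathcal A$ be a $\Gamma_H$-equivariant Hermitian holomorphic line bundle on $H$ with Chern form $w\vartheta$, where $w$ is a positive integer. Then, uniformly in $\mathcal A$ as $w\to\infty$,
$$\dim H^0(H,\mathcal A)^{\Gamma_H}\leq\Vol(H/\Gamma_H)\,w^{N-1}+o(w^{N-1}).$$
\end{Lem}
\begin{proof}
Choose $x_0\in H$ with trivial stabilizer in $\Gamma_H$. Let $\mathcal B$ be any equivariant Hermitian line bundle with Chern form $w'\vartheta$. Use the Harish-Chandra coordinates centred at $x_0$. As $H$ is simply connected, $\mathcal B$ has a holomorphic section $s$ with $|s|=h^{w'}$, where $h$ is a fixed negative power of the Bergman kernel on the diagonal, normalized by $h(x_0)=1$. We have $h<1$ away from $x_0$, and $h$ decays exponentially with the distance.

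So there is $w_0$, independent of $\mathcal B$, such that for $w'\geq w_0$ the Poincar\'e series $\sum\gamma^*s$ converges locally uniformly and $\sum_{\gamma\neq1}h(\gamma x_0)^{w'}<1$. The series is then a non-zero invariant section of $\mathcal B$.

Apply this to $\mathcal B=K_H^{m}\otimes\mathcal A^{-1}$, where $m$ is the smallest integer as in (L3) with $(k-1)m\geq w+w_0$. Multiplication by the section embeds $H^0(H,\mathcal A)^{\Gamma_H}$ in $H^0(H,K_H^m)^{\Gamma_H}$. Since $(k-1)m=w+O(1)$, the result follows from (L3).
\end{proof}

\begin{Thm}\label{form}
There are absolute constants $\eta>0$ and $N_0$ with the following property. Let $D$ be a ball or a domain of type IV of dimension $N\geq N_0$, and let $\Gamma\subset\Aut(D)$ be any lattice. Then for some $m>0$ there is a non-zero $m$-canonical form, regular on the smooth locus of $X$, which vanishes to order at least $\eta Nm$ along every branch divisor.
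\end{Thm}
\begin{proof}
Let $m$ be large and divisible, and put $w=km$. By (L3), the space $H^0(D,K_D^m)^\Gamma$ has dimension $\Vol(X)w^N+o(w^N)$.

Let $H$ be a mirror of order $r$, with conormal bundle $\mathcal N$. If a section vanishes to order at least $j$ along $H$, its $j$-th Taylor coefficient is a section of $K_D^m|_H\otimes\mathcal N^j$ invariant under the stabilizer of $H$. The reflections in $H$ force it to vanish unless $r\mid m+j$. In that case the bundle is $\Gamma_H$-equivariant, and by adjunction it has Chern form $(w+j)\vartheta$. By Lemma \ref{twist}, vanishing to order at least $t_0rw$ along $H$ imposes at most
$$\sum_{\substack{0\leq j<t_0rw\\ r\mid m+j}}\Vol(H/\Gamma_H)(w+j)^{N-1}+o(w^N)$$
conditions. The total over all orbits of mirrors is $\Sigma(t_0)w^N+o(w^N)$. Comparing term by term and using Proposition \ref{volume}, we find for $N$ large
$$\Sigma(t_0)\leq\Big(\frac{1+2t_0}{1+4t_0}\Big)^N\Sigma(2t_0)\leq\Big(\frac{1+2t_0}{1+4t_0}\Big)^NN^{c_2}\Vol(X)<\Vol(X).$$

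So some non-zero section satisfies all the conditions. As a form on $X$, its order along a branch divisor of index $r$ is at least
$$\frac{t_0rw-m(r-1)}r\geq(t_0N-1)m,$$
and it is regular along all other divisors. We take $\eta=t_0/2$.
\end{proof}

\section{Birational period maps}
In this section $g\geq4$, the pair $(g,n)$ satisfies the conclusion of Theorem \ref{div}, and
$$\mathcal P:\Uh\dashrightarrow X=D/\Gamma$$
is a birational map to an arbitrary locally symmetric variety. We put $N=3g-3+n$.

\subsection{Reduction to reflection groups}
Write $X=X'/G$ with $X'=\prod X_j$ as in (L1). Passing to a smaller subgroup, we may assume that the one-dimensional factors $X_j$ have geometric genus at least two. The action of $G$ extends when we replace these factors by their smooth completions. The new quotient is again locally symmetric, for the group of all lifts of $G$ to the universal cover, and it contains $X$ as an open set. So from now on \emph{the one-dimensional factors $X_j$ are compact}.

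\begin{Lem}\label{open}
The map $\mathcal P$ is an open embedding outside a closed subset of $\Uh$ of codimension at least two.
\end{Lem}
\begin{proof}
Let $E\subset\Uh$ be a prime divisor. Extend its valuation to the function field of $X'$. The residue field of the extension is finite over $\C(E)$, so it is of general type. Consider the centre of this valuation on a smooth toroidal compactification of $X'$. It is a divisor, since otherwise the residue field would be ruled \cite{Ab}. It is not a boundary divisor, by (L1). So $E$ corresponds to a prime divisor of $X$. Since $X$ is normal, $\mathcal P$ is a local isomorphism at the generic point of $E$.
\end{proof}

\begin{Lem}\label{product}
The variety $U$ is not birational to a product of two varieties of positive dimension.
\end{Lem}
\begin{proof}
Suppose that it is birational to $Y=Y_1\times Y_2$, with $Y_i$ smooth and projective. No divisor of $\Uh$ is ruled, so $\Uh$ embeds in $Y$ outside a subset of codimension at least two. Let $U'\subset U$ be the part of $U$ which embeds. By (M5), $Y$ is simply connected, so $\Pic Y=\Pic Y_1\times\Pic Y_2$.

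Let $B$ be the reduced divisorial part of $Y\setminus U'$. By (M4) the regular functions on $U'$ are constant, so $h^0(Y,B)=1$. The K\"unneth formula then gives $B=B_1\times Y_2+Y_1\times B_2$. Put $V_i=Y_i\setminus B_i$. The complement of $U'$ in $V_1\times V_2$ has codimension at least two, so
$$\pi_1(U)=\pi_1(V_1)\times\pi_1(V_2).$$
The divisor $\Delta_0$ gives a component of $B$, say of $B_1\times Y_2$. A loop around it generates $\pi_1(U)$ as a normal subgroup, so $V_2$ is simply connected.

For general $y\in V_1$, the variety $S=U'\cap(\{y\}\times V_2)$ is then simply connected and of positive dimension. Bounded holomorphic functions on $S$ are constant. The map $S\to\M^0_g$ lifts to Teichm\"uller space, which is a bounded domain, so it is constant. Thus $S$ lies in a fibre $C^n$. It then lifts to a polydisc, which is absurd.
\end{proof}

\begin{Prop}\label{refl}
The group $\Gamma$ is generated by reflections, and $D$ is a ball or a domain of type IV.
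\end{Prop}
\begin{proof}
Let $W\subset\Gamma$ be the normal subgroup generated by the reflections. The map $D/W\to X$ is a connected unramified covering outside a subset of codimension at least two. By Lemma \ref{open} and (M5), it is trivial over a dense Zariski open set. Hence $W=\Gamma$.

Join two irreducible factors of $D$ by an edge if a reflection in $\Gamma$ exchanges them. By (L2), each reflection only involves one connected component of this graph. So $\Gamma$ and $X$ are products over the components. By Lemma \ref{product} the graph is connected. If it has one vertex, we conclude by (L2).

Otherwise $D=\mathbb D^N$ is a polydisc. We identify the factors so that the reflections along a spanning tree become transpositions. Then $S_N\subset\Gamma$. Put
$$\Lambda=\{a\in\Aut(\mathbb D):(a,a^{-1},1,\dots,1)\in\Gamma\},\qquad\Lambda_0=\{a:(a,1,\dots,1)\in\Gamma\}.$$
Conjugating $(b,b^{-1},1,\dots)\circ(12)$ by $(a,1,a^{-1},1,\dots)$ gives $(ab,(ab)^{-1},1,\dots)\circ(12)$. So $\Lambda$ is a discrete group, and $\Lambda_0$ is a normal subgroup of it. All reflections of $\Gamma$ lie in the discrete group $\Lambda^N\rtimes S_N$, which therefore contains the lattice $\Gamma$ with finite index. Hence $\Lambda/\Lambda_0$ is finite, and $X$ is a finite quotient of $C_0^N$, where $C_0=\mathbb D/\Lambda_0$. The curve $C_0$ is compact by our convention.

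The normal variety $X$ has a simply connected Zariski open subset, so $H^1(X,\Q)=0$. This implies $H^1(C_0,\Q)^\Lambda=0$. The elements $(a,1,a^{-1},1,\dots)$ and their conjugates then show that an invariant class in $H^2(C_0^N,\Q)$ has no K\"unneth components of type $H^1\otimes H^1$. So $b_2(X)=1$. As $X$ is projective and $\Q$-factorial, the closure of $\mathcal P(\Delta_0)$ is ample, and its complement is affine. By Lemma \ref{open} this gives non-constant regular functions on $U$, contradicting (M4).
\end{proof}

\subsection{The finiteness theorem}
Assume from now on that $N\geq N_0$. Let $R\subset U$ be the sum of the prime divisors which $\mathcal P$ sends to branch divisors of $D\to X$. By Proposition \ref{refl}, Theorem \ref{form} applies, and we may take $\eta$ rational. Pulling back the form by Lemma \ref{open}, we see that
\begin{equation}\label{eff}
K_U-\eta NR=13\lambda+\sum_{i=1}^n\psi_i-\eta NR\quad\text{is $\Q$-effective}.
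\end{equation}
Here $\psi_i$ is the pull-back of $\omega$ from the $i$-th factor. We call a prime divisor of $U$ \emph{horizontal} if it dominates $\M_g^0$, and \emph{vertical} otherwise.

\begin{Lem}\label{vertical}
If $g-1>6/\eta$, then $R$ has no vertical components.
\end{Lem}
\begin{proof}
By (M4), a vertical component has class $a\lambda$ with $a\geq1$. Let $B\subset\M_g^0$ be a complete curve through a general point. The class $(13-\eta Na)\lambda+\sum\psi_i$ is $\Q$-effective on the inverse image of $B$. We intersect it with the product $\psi_1\cdots\psi_n$ of nef classes. Since $\kappa=12\lambda$ on $B$ and $\lambda\cdot B>0$, we get
$$(13-\eta Na)(2g-2)^n+12n(2g-2)^{n-1}\geq0.$$
So $\eta N\leq13+6n/(g-1)<6N/(g-1)$, a contradiction.
\end{proof}

\begin{Lem}\label{horizontal}
If $\eta N>2g-2$, then $R$ has no horizontal components. If $g$ is large enough, then for any $n$ the horizontal components of $R$ are diagonals.
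\end{Lem}
\begin{proof}
A horizontal component $E$ has degree $d>0$ on the $i$-th coordinate curves $C$, for some $i$. Restricting \eqref{eff} to a general one gives $\eta Nd\leq2g-2$. This proves the first statement, and it shows that $d<1/\eta$. So for $g$ large, $d+1$ is less than the gonality $\lfloor(g+3)/2\rfloor$ of a general curve $C$.

Let $p=(p_j)_{j\neq i}$ be the other coordinates, and let $E_p\subset C$ be the divisor cut by $E$. It is reduced for general $(C,p)$. By (M4) there are integers $a$ and $b_j$ such that
$$E_p\sim aK_C+\sum_{j\neq i}b_jp_j.$$
Since $0<d<2g-2$, some $b_j$ is non-zero. Differentiate the corresponding relation between abelian integrals with respect to $p_j$. We find that every holomorphic $1$-form vanishing on $E_p$ vanishes at $p_j$. If $p_j\notin E_p$, the Riemann--Roch theorem gives $h^0(E_p+p_j)\geq2$, against the bound on the gonality. So $p_j\in E_p$ for general $(C,p)$, and $E$ is the diagonal $p_i=p_j$.
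\end{proof}

\begin{Thm}\label{main}
There are only finitely many pairs $(g,n)$, with $g\geq4$ and $n\geq0$, such that $\M_{g,n}$ is birational to a locally symmetric variety.
\end{Thm}
\begin{proof}
The assumptions made in this section exclude only finitely many pairs. It is enough to reach a contradiction when $g$ is large, and when $g$ is fixed and $n$ is large.

Let $X^0\subset X$ be the image of the points of $D$ with trivial stabilizer. If a dense Zariski open set $V\subset U$ embeds in $X^0$, the covering by $D$ gives a homomorphism $\pi_1(V)\to\Gamma$. It is surjective, because the inverse image of $V$ in $D$ is connected. By Lemma \ref{open}, we can take for $V$ the complement of $R$ and of a subset of codimension at least two.

\smallskip
\noindent\emph{i) $g$ is large.} By Lemmas \ref{vertical} and \ref{horizontal}, $R$ is contained in the union of the diagonals. By (M5), $\Gamma$ is then generated by the images of at most $2g+n+1$ loops around $\Delta_0$. Since $\Delta_0$ corresponds to a divisor of $X$, each of these images is a reflection or the identity. The roots of these reflections span a $\Gamma$-invariant subspace of $L$. It is non-zero, since $\Gamma\neq1$, and its dimension is at most
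$$2g+n+1\leq N<\dim_\F L.$$
This contradicts the Borel density theorem.

\smallskip
\noindent\emph{ii) $n\geq2$ and $\eta N>2g-2$.} By Lemma \ref{horizontal}, $U\setminus R$ is the whole fibre power over an open subset of $\M_g^0$. We get a surjection $\pi_1(U\setminus R)\to\Gamma$. The coordinate curves of the first and of the second factor are the fibres of two fibrations of $U\setminus R$. So the images of their fundamental groups are normal subgroups of $\Gamma$, and they commute with each other.

The Lie algebra of $\Aut(D)$ is simple. So, by the Borel density theorem, a non-trivial normal subgroup of $\Gamma$ has trivial centralizer. Hence one of the two subgroups is trivial. A general coordinate curve of that factor lies in $V$, and it lifts to $D$. This is impossible, since the curve is compact and $D$ is a bounded domain.
\end{proof}

\begin{Cor}
There is $g_0$ such that, for $g\geq g_0$ and $n\geq 0$, the function field of $\M_{g,n}$ is not isomorphic over $\C$ to the field of automorphic functions of any lattice acting on a bounded symmetric domain.\qed
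\end{Cor}

The constructions of \cite{K1,K2,AK} identify an open subset of $\M_g$ with an open subset of a Shimura subvariety of a moduli space of Hodge structures. This cannot be done in large genus, whatever Hodge structure is attached to the curve.

\begin{Cor}
Let $g\geq g_0$. No generically injective rational map from $\M_g$ to a Shimura variety has image dense in a Shimura subvariety.
\end{Cor}
\begin{proof}
The normalization of an irreducible Shimura subvariety is a locally symmetric variety.
\end{proof}

\begin{Rem}
Some condition on the genus is needed in Theorem \ref{main}: every $\M_{0,n}$ is rational, hence birational to a product of modular curves. For $g=3$ our proof breaks down at Theorem \ref{div}, because $\Delta_0$ is then birationally fibred in abelian surfaces for all $n$. The theorem does not decide any particular small genus. For instance, it leaves open whether $\M_5$ has a model defined by periods.
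\end{Rem}

\appendix
\section{Curves and locally symmetric varieties}
\subsection{Moduli of curves}
A general reference is \cite{ACG}.

\smallskip
\noindent(M1) On the stack of stable curves, with universal curve $\pi$, we have $\Omega(\log\delta)=\pi_*\omega^2$, and this bundle has first Chern class $13\lambda-\delta$. The class $\kappa=\pi_*(\omega\cdot\omega)=12\lambda-\delta$ is ample. The class $\lambda$ is semiample, and it is big on every subvariety meeting $\M_g$. The class $\omega$ is nef, and it is big on every subvariety of $\Mb_{g,1}$ meeting $\M_{g,1}$ \cite{Ke}.

\smallskip
\noindent(M2) Let $\sigma\neq1$ be an automorphism of a stable curve $C$ of genus at least four. Its age on the cotangent space $H^0(C,\Omega_C\otimes\omega_C)$ of the Kuranishi space is at least one, unless $\sigma$ is an \emph{elliptic tail automorphism} \cite[Theorem 2]{HM}. This means that $\sigma$ is the identity outside a component of arithmetic genus one which meets the rest of $C$ in one point.

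\smallskip
\noindent(M3) For $g\geq24$ the space $\M_g$ is of general type. The Brill--Noether divisor for $g$ odd, and the Petri divisor for $g$ even, have class proportional to $s\lambda-\delta_0-\sum_{i\geq1}b_i\delta_i$, where $b_i\geq b_1$ and both $s$ and $b_1$ tend to $6$ as $g\to\infty$ \cite{HM,EH}. In particular $6.1\lambda-\delta_0-5\delta'$ is $\Q$-effective for $g$ large.

\smallskip
\noindent(M4) Let $g\geq4$. Then $\Pic\M_g^0=\Z\lambda$, and $\Pic U$ is generated by $\lambda$, the $\psi_i$ and the diagonals \cite{AC}. The complement of $\M_g^0$ in the Satake compactification has codimension at least two. So two general points of $\M_g^0$ lie on a complete curve in $\M_g^0$, which can be chosen to meet any given divisor. Hence every prime divisor of $\M_g^0$ has class $a\lambda$ with $a\geq1$, and the regular functions on $U$ are constant.

\smallskip
\noindent(M5) For $g\geq4$, the fundamental group of the complement of the diagonals in $U$ is the pure mapping class group. It is generated by at most $2g+n+1$ Dehn twists along non-separating curves (Humphries' generators, see \cite[\S4.4]{FM}). These twists are loops around $\Delta_0$. In particular $\Uh$ is simply connected.

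\subsection{Locally symmetric varieties}
Let $X=D/\Gamma$.

\smallskip
\noindent(L1) The group $\Gamma$ has a normal subgroup of finite index which is a product of neat irreducible lattices. So $X=X'/G$, with $G$ finite and $X'=\prod X_j$. By Margulis' arithmeticity theorem, each $X_j$ is a curve, a ball quotient or an arithmetic quotient. It is quasi-projective and has a smooth projective toroidal compactification \cite{BB,AMRT,Mok}. If $\dim X_j\geq2$, each boundary divisor is covered by positive-dimensional images of algebraic tori or abelian varieties, so it is not of general type.

\smallskip
\noindent(L2) A \emph{reflection} is a non-trivial element of $\Gamma$ which fixes a hypersurface pointwise. Its differential at a fixed point shows that it either acts on only one irreducible factor of $D$, or has the form $(z_i,z_j)\mapsto(az_j,a^{-1}z_i)$ on two discs and is the identity on the other factors. The only irreducible domains with reflections are the balls and the domains of type IV \cite{Me}. In dimension at least three their reflections are the maps $\sigma_v$ of Section 2. The branch locus of $D\to X$ is that of $X'\to X$, so it is algebraic. Algebraic subvarieties of $X$ have finite volume by the Schwarz lemma. Hence $\Gamma_H$ is a lattice for every mirror $H$.

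\smallskip
\noindent(L3) Let $D$ be a ball or a domain of type IV, of dimension $N\geq3$. The invariant holomorphic sections of $K_D^m$ are rational forms on $X$. As $m$ tends to infinity through the multiples of a suitable integer,
$$\dim H^0(D,K_D^m)^\Gamma=\frac{m^N}{N!}\int_Xc_1(K_D)^N+o(m^N).$$
This follows from the Koecher principle and the proportionality theorem \cite{BB,Mu}, applied to $X'$, by taking $G$-invariants. For non-arithmetic ball quotients see \cite{Mok} and \cite[\S2]{Hw}.

\end{document}
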